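# Host's theorem for the Gauss map, and continued fractions on self-conformal sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let μ be invariant and ergodic for $x\mapsto\beta x \bmod 1$, with positive entropy. We prove that μ-almost every number has a normal continued fraction expansion, and that this persists under every $C^1$ change of coordinates. For ergodic measures on nonlinear self-conformal sets we prove the same conclusion, apart from one explicit arithmetic obstruction. The proof runs the digits through a group automaton whose state space is the space of lattices.

## 1. Introduction

A real number is *CF-normal* if its fractional part equidistributes for the Gauss measure under the Gauss map. Put
$$G=\mathrm{PGL}_2(\mathbb R),\qquad \Gamma=\mathrm{PGL}_2(\mathbb Z),\qquad X=G/\Gamma,$$
and let $m_X$ be the invariant probability measure on $X$. We regard elements of $G$ as Möbius maps and write $u_t(y)=y+t$, $[b](y)=by$ and $a_t=[e^t]$.

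Call $x$ *generic* if $(a_tu_{-x}\Gamma)_{t\ge0}$ equidistributes for $m_X$. Generic numbers are CF-normal [SW, §13].

### Previous results

Let $T_\beta x=\beta x\bmod 1$, and let μ be $T_b$-invariant and ergodic with positive entropy, where $b\ge2$ is an integer. Host [H] proved that μ-almost every point is normal in every base coprime to $b$. Hochman and Shmerkin [HS] extended this to all multiplicatively independent bases. They also proved normality in integer bases for typical points of fractals defined by continued fractions. They asked for results in the reverse direction, with the Cantor measure as a test case, and explained that their method does not seem to apply to the Gauss map.

The known results in that direction are of two kinds.

**General invariant measures.** Einsiedler, Fishman and Shapira [EFS] proved that μ-almost every point has unbounded partial quotients. If μ has no escape of mass on average in $X$, they showed that every finite pattern occurs, and Shi [Sh] proved equidistribution after averaging over μ. Whether invariance excludes escape of mass on average is left open in [EFS, §1]. Aka and Gonen Cohen [AG] recently proved non-escape and averaged equidistribution for the related problem of Hecke neighbours of $a_t$-invariant measures.

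**Independent or Markov digits.** Simmons and Weiss [SW] proved almost sure CF-normality for self-similar measures, including the Cantor measure, and treated certain systems of Möbius maps. Prohaska and Sert [PS] extended the self-similar case to Markov measures. Bénard, He and Zhang [BHZ] proved effective equidistribution for self-similar measures, and the recent preprint [Im] treats images of self-similar measures.

### New results

Let $I$ be a compact interval and $\mathcal A$ a finite alphabet. For $i\in\mathcal A$, let $\varphi_i:I\to I$ be $C^{1+\alpha}$ with $0<|\varphi_i'|\le\lambda<1$. No separation condition is imposed. Let $P$ be **any** ergodic invariant measure for the shift σ on $\Omega=\mathcal A^{\mathbb Z}$. Put
$$\Phi_n=\varphi_{\omega_0}\circ\dots\circ\varphi_{\omega_{n-1}},\qquad \{x(\omega)\}=\bigcap_n\Phi_n(I),\qquad x_n=x(\sigma^n\omega).$$
Thus $x_0=\Phi_n(x_n)$. Let μ be the law of $x$, and let $\mathcal F_n$ be generated by the $\omega_k$ with $k<n$.

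Call $P$ *non-degenerate* if $x$ is not almost surely equal to an $\mathcal F_0$-measurable function. This holds whenever μ has positive dimension (Lemma 1).

**Theorem A.** *Let $\beta>1$, and let μ be $T_\beta$-invariant and ergodic with positive entropy. For every $C^1$ diffeomorphism $f$ of $\mathbb R$, the number $f(x)$ is generic, and hence CF-normal, for μ-almost every $x$. More generally, this holds whenever the $\varphi_i$ are affine and $P$ is non-degenerate.*

Integrating over μ shows that there is no escape of mass on average. This answers that question of [EFS] on the circle.

**Theorem B.** *Let $P$ be non-degenerate, and let $f:I\to\mathbb R$ be $C^{1+\alpha}$ with $f'\ne0$. Almost surely, either $f(x_0)$ is generic, or $f(x_n)\in\Gamma f(x_0)$ for a set of $n$ of positive lower density.*

The second alternative does occur, for instance for inverse branches of the Gauss map. For analytic systems we obtain an exact criterion.

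**Theorem C.** *If the $\varphi_i$ are real-analytic, the following are equivalent.*

1. *For every non-degenerate ergodic $P$, μ-almost every point is CF-normal.*
2. *The semigroup generated by the $\varphi_i$ does not contain two non-commuting elements of Γ.*

For example, take $\varphi_\pm(y)=\pm\sqrt{y+3}$. Then every ergodic measure of positive entropy on the Julia set of $y^2-3$ is carried by CF-normal numbers.

**Corollary D.** *A nonconstant real-analytic function on an open interval maps CF-normal numbers to CF-normal numbers if and only if it belongs to $\mathrm{PGL}_2(\mathbb Q)$.*

The "if" part is Vandehey's theorem [V]. For the analogous question in integer bases, see Manai [Ma].

What is new is the passage to arbitrary ergodic digit processes and to arbitrary nonlinear systems. No novelty is claimed for the Bernoulli case of Theorem A.

### Method

Carton and Vandehey [CV] study a *group automaton*, one in which every input symbol permutes the states. They augment the shift by the automaton, exploit the fact that runs can be reversed, and finish with the Pyatetskii-Shapiro criterion. Our setting resembles theirs, with the infinite state space $X$, and we borrow their terminology and, in Lemma 6, their Pyatetskii-Shapiro step. The main task is the classification of invariant measures of the augmented system. Reversibility supplies the filtration in §2 and the backward argument that produces entropy in §5.

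The classification also uses the exponential drift of Benoist and Quint [BQ], in the form with stable pairs and a resampled future due to Eskin and Mirzakhani [EM] and Eskin and Lindenstrauss [EsL]. The isolation argument in §6 is modelled on [BQ] and [EMM]. The theorems of those papers do not cover general ergodic inputs, so we prove what we need.

## 2. The automaton

**Lemma 1.**

(a) *If $P$ is non-degenerate, the law of $x$ given $\mathcal F_0$ is almost surely non-atomic.*

(b) *$P$ is non-degenerate if μ is not carried by a set of Hausdorff dimension zero. It is also non-degenerate if it has positive entropy and $x$ determines $\omega_0$.*

*Proof.* (a) Let $p_\omega\in\ell^2(\mathbb R)$ record the masses of the atoms of the conditional law. Then $p_\omega=\mathbb E[(\varphi_{\omega_0})_*p_{\sigma\omega}\mid\mathcal F_0]$, a finite convex combination. Each $(\varphi_i)_*$ is an isometry, so
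$$\mathbb E\|(\varphi_{\omega_0})_*p_{\sigma\omega}-p_\omega\|^2=\mathbb E\|p_{\sigma\omega}\|^2-\mathbb E\|p_\omega\|^2=0.$$
Hence $p_\omega=(\Phi_n)_*p_{\sigma^n\omega}$ for all $n$, and $p_\omega$ is supported on $\{x(\omega)\}$. Its norm is invariant, so it is constant. If the norm is positive, then $x$ is the unique atom and is $\mathcal F_0$-measurable.

(b) Suppose $x$ is $\mathcal F_0$-measurable. If $x$ determines $\omega_0$, the entropy $H(\omega_0\mid\mathcal F_0)$ vanishes. In general, the word $W=\omega_0\dots\omega_{n-1}$ determines the cell of $x$ in a grid of mesh $\lambda^n$ up to $O(1)$ choices. So the entropy of this cell is at most
$$H(W)-H(W\mid\mathcal F_0)+O(1)=o(n).$$
By Fatou's lemma the lower local dimension of μ vanishes almost everywhere, so μ is carried by a set of dimension zero. ∎

The first assertion of Theorem A follows from the second. Take $\varphi_i(y)=(y+i)/\beta$ for $0\le i\le\lfloor\beta\rfloor$, and let $P$ be the two-sided digit process.

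From now on $P$ is non-degenerate, and $f$ is as in Theorem A or Theorem B. The next lemma is the usual limiting linearization, which goes back to Sullivan.

**Lemma 2.** *There are a continuous map $g$ from Ω to the affine group, a continuous $\xi:\Omega\to\mathbb R$, and affine maps $B_n=B_n(\omega)$, $n\geq 0$, with the properties below. Write $g_n=g\circ\sigma^n$, $\xi_n=\xi\circ\sigma^n$ and $g^{(n)}=g_{n-1}\cdots g_0$, and let $1/\rho_n$ be the slope of $g^{(n)}$.*

(a) *$g$ is $\mathcal F_1$-measurable, $g_n\xi_n=\xi_{n+1}$, and the law of ξ given $\mathcal F_0$ is almost surely non-atomic.*

(b) *$|\rho_n|=O(\lambda^n)$, uniformly in ω.*

(c) *$B_n$ is $\mathcal F_n$-measurable, and its slope has modulus $\asymp1/|\rho_n|$. Moreover $B_nf(x_0)-\xi_n\to0$, and $B_{n+1}=e_ng_nB_n$ with $e_n\to1$. In Theorem B, $e_n=1+O(\lambda^{\alpha n})$.*

(d) *If the $\varphi_i$ are affine, $g(\omega)$ depends only on $\omega_0$.*

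*Proof.* Fix $y_0\in I$. For a map ψ with nonvanishing derivative, put
$$A_\psi(y)=\psi(y_0)+\psi'(y_0)y,\qquad \widehat\psi=A_\psi^{-1}\psi.$$
By bounded distortion, $\log|\psi'|$ is α-Hölder uniformly over all compositions ψ of the $\varphi_i$. The chain rule then gives
$$\|\widehat{\psi\Phi_n}-\widehat{\Phi_n}\|_{C^1}=O(\lambda^{\alpha n}).$$
The same estimate holds for $\psi=f$, with $o(1)$ on the right if $f$ is only $C^1$.

Consequently the normalizations of $\varphi_{\omega_{-k}}\cdots\varphi_{\omega_{-1}}$ converge in $C^1$ to a map $H_\omega$. It depends continuously on the past, satisfies $H_\omega'\asymp1$, and obeys $\widehat{H_\omega\varphi_{\omega_0}}=H_{\sigma\omega}$. Define
$$g(\omega)=A_{H_\omega\varphi_{\omega_0}}^{-1},\qquad \xi(\omega)=H_\omega(x(\omega)),\qquad B_n=A_{f\Phi_n}^{-1}.$$
Then $g^{(n)}H_\omega\Phi_n=H_{\sigma^n\omega}$. With Lemma 1 this gives (a), (b) and the slope estimate.

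Also $B_nf\Phi_n=\widehat{f\Phi_n}$ differs from $H_{\sigma^n\omega}$ by the error above. Evaluating at $x_n$ gives the limit in (c). Composing with $\varphi_{\omega_n}$ and taking the affine approximation at $y_0$ compares $B_nB_{n+1}^{-1}$ with $g_n^{-1}$, which gives the rest of (c). In the affine case $H_\omega(y)=y-y_0$, which gives (d). ∎

The *augmented system* is the homeomorphism
$$F(\omega,z)=(\sigma\omega,\ g(\omega)z)$$
of $\Omega\times X$. Write $F^n(\omega,z)=(\sigma^n\omega,z_n)$ for $n\in\mathbb Z$. Our aim is to understand the approximate run $Z_n=B_n\Gamma$.

An $F$-invariant probability measure $Q=\int\delta_\omega\times\theta_\omega\,dP$ is *causal* if $\theta_\omega$ is $\mathcal F_0$-measurable. Equivalently, the state is independent of the future input given the past input. The measure $P\times m_X$ is causal.

On a probability space carrying ω, call a filtration $\mathcal G_n\supset\mathcal F_n$ *admissible* if $(\omega_k)_{k\ge n}$ has the same law given $\mathcal G_n$ as given $\mathcal F_n$.

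Under a causal measure, let $\mathcal G_n$ be generated by $\mathcal F_n$ and $z_n$. These σ-algebras increase because runs are reversible: $z_n=g_n^{-1}z_{n+1}$. They form an admissible filtration. The same holds for two states $z,z'$ drawn independently from $\theta_\omega$.

## 3. Nearby states usually separate

Identify the Lie algebra of $G$ with the vector fields $V(y)\partial_y$, where $V$ is a polynomial of degree at most 2, and use the Euclidean norm on coefficients. The adjoint action is push-forward. In particular, an affine map $h$ of slope $b$ satisfies $(h_*V)(hy)=bV(y)$.

The norm defines a right-invariant metric on the identity component of $G$, and a metric on $X$. We denote both by $d$. Each $h\in G$ acts on $X$ with Lipschitz constant $\|\mathrm{Ad}\,h\|$. Fix the constants
$$c=-\tfrac12\log\lambda,\qquad \chi=-\tfrac\alpha3\log\lambda,\qquad C=\max\Big\{c,\ 2\chi,\ \log\big(2\sup_\omega\|\mathrm{Ad}\,g(\omega)^{\pm1}\|\big)\Big\}.$$
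They do not depend on the small parameters chosen below.

Given $\delta>0$, say that time $n$ is *bad* for $V$ if $V\ne0$ and $|V(\xi_n)|\le\delta\|V\|$.

**Lemma 3.** *For every $\varepsilon>0$ there are $\delta,\eta>0$ and a measurable $\kappa:\Omega\to[0,1]$ with $\int\kappa\,dP<\varepsilon$, such that the following holds. If $(V_n)$ is adapted to an admissible filtration and $J$ is a finite interval of integers, then*
$$\#\{n\in J:\ n\text{ is bad for }V_n\}\le\sum_{n\in J}\kappa(\sigma^n\omega)+\varepsilon|J| \tag{1}$$
*except with probability $O_\varepsilon(e^{-\eta|J|})$. In particular, the bad times $n\ge0$ almost surely have upper density at most $2\varepsilon$.*

*Proof.* Put $\kappa=\sup_{\|V\|=1}P(|V(\xi)|\le3\delta\mid\mathcal F_0)$. On the bounded range of ξ, the set $\{|V|\le3\delta\}$ is covered by two intervals whose lengths tend to zero with δ, uniformly in $V$. By non-atomicity, $\int\kappa\,dP<\varepsilon$ for small δ.

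For large $k$, approximate ξ uniformly by an $\mathcal F_k$-measurable function $\xi'$. Let $b_n$ be the indicator of the event that $V_n\ne0$ and $|V_n(\xi'(\sigma^n\omega))|\le2\delta\|V_n\|$. Then $b_n=1$ at bad times, $b_n$ is $\mathcal G_{n+k}$-measurable, and $\mathbb E[b_n\mid\mathcal G_n]\le\kappa(\sigma^n\omega)$.

Azuma's inequality on each residue class modulo $k$ gives (1). The last assertion follows from Borel–Cantelli and the ergodic theorem. ∎

Given ε, and hence δ, we now choose an integer $L$. For $h=g^{(L)}(\sigma^n\omega)$ we have $(h_*V)(\xi_{n+L})=V(\xi_n)/\rho_L(\sigma^n\omega)$. By Lemma 2(b), we can take $L$ so large that
$$\|h_*V\|\ge4e^{cL}\|V\|\quad\text{if $n$ is not bad for $V$.} \tag{2}$$
Suppose $z$ lies in a fixed compact set and $z'=\exp(V)z$, with $V$ sufficiently small in terms of that set and $L$. We call $V$ the *displacement* from $z$ to $z'$. Then (2) gives
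$$d(hz,hz')\ge2e^{cL}d(z,z')\quad\text{if $n$ is not bad for $V$.} \tag{3}$$
At times when no displacement is defined, we take $V_n=0$ in Lemma 3.

The following deterministic lemma takes the place of a Margulis function.

**Lemma 4.** *Let $R\ge0$ and $R_1=R+2CL$. Let $D_n\ge0$, $n\ge m$, satisfy $|D_{n+1}-D_n|\le C$. Suppose that $D_{n+L}\le D_n-cL$ whenever $n\in[m,N)\setminus\mathcal E$ and $D_n\ge R$. Then*
$$D_N+c\,\#\{n\in[m,N):D_n\ge R_1\}\le D_m+2C\,\#(\mathcal E\cap[m,N))+R+3CL. \tag{4}$$

*Proof.* Put $E_n=(D_n-R-CL)^+$. For $n\in[m,N)$,
$$E_{n+L}-E_n\le2CL\,1_{\mathcal E}(n)-cL\,1_{\{D_n\ge R_1\}}.$$
Indeed, for $n\in\mathcal E$ the left side is at most $CL$. If $D_n<R$, both terms on the left vanish. The remaining case follows from the hypothesis.

Now sum over $n$. The left side telescopes to
$$\sum_{j<L}(E_{N+j}-E_{m+j})\ge L(D_N-D_m-R-3CL).\qquad∎$$

## 4. Limit measures

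**Proposition 5.** *Almost surely, the measures $\frac1N\sum_{n<N}\delta_{(\sigma^n\omega,Z_n)}$ are tight and all their limits are causal. Almost every ergodic component of a causal measure is causal.*

*Proof. Tightness.* The set $\mathcal N=\{\pm(qy-p)^2:\gcd(p,q)=1\}$ of vector fields is Γ-invariant. For $z=h\Gamma$, let $\ell(z)$ be the least norm of an element of $h_*\mathcal N$. Up to sign, these elements are the squares of the primitive vectors of a unimodular lattice of linear forms. Hence the sets $\{\ell\ge r\}$ are compact by Mahler's criterion, and at most one pair $\pm V$ has norm below a certain absolute constant.

Let $V_n$ realize $\ell(Z_n)$, and put $D_n=\log^+(1/\ell(Z_n))$. If $D_n$ is large, the image of $V_n$ is still shortest $L$ steps later. Since $e_n\to1$, (2) shows that Lemma 4 applies for large $m$ and $R$, with $\mathcal E$ the set of bad times. So $\{n:D_n\ge R_1\}$ has upper density at most $4C\varepsilon/c$. As ε is arbitrary, tightness follows.

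*Causality.* A limit $Q$ has marginal $P$, and it is invariant because $e_n\to1$. Let $a$ depend on finitely many nonnegative coordinates, let $b$ depend on finitely many negative coordinates, and let $\psi\in C_c(X)$. Put $\bar a=\mathbb E[a\mid\mathcal F_0]$. The terms
$$(a-\bar a)(\sigma^n\omega)\,b(\sigma^n\omega)\,\psi(Z_n)$$
are bounded martingale differences along each residue class of a suitable modulus. Their averages therefore tend to zero; this device is also used in [HS].

Approximating $\bar a$ in $L^1(P)$ by continuous functions, and controlling the error by the ergodic theorem, we obtain
$$\int(a-\bar a)\,b\,\psi\,dQ=0. \tag{5}$$
Countably many of these identities characterize causality.

*Components.* The $\mathcal G_n$ increase to the full σ-algebra. For an invariant set $E$, the norm $\|1_E-\mathbb E[1_E\mid\mathcal G_n]\|_2$ is independent of $n$ and tends to zero. So $E\in\mathcal G_0$ modulo null sets. Thus (5) remains true with the factor $1_E$ inserted, and hence it holds for almost every component. ∎

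The next lemma is the Pyatetskii-Shapiro step.

**Lemma 6.** *If $(\sigma^n\omega,Z_n)$ equidistributes for $P\times m_X$, then $f(x_0)$ is generic.*

*Proof.* Write the slope of $B_n$ as $\pm e^{t_n}$. Then $t_n\ge cn-O(1)$, and $t_{n+1}-t_n\le C_1$ for some constant $C_1$. By Lemma 2(c),
$$a_{t_n}u_{-f(x_0)}\Gamma=[\pm1]\,u_{-\xi_n+o(1)}Z_n.$$
The intervals $[t_n,t_n+C_1]$ with $n\le T/c+O(1)$ cover $[t_0,T]$. So the empirical measures of the $a_t$-orbit are tight.

For $0\le\psi\in C_c(X)$, apply the hypothesis to the function
$$(\omega,z)\mapsto\sum_\pm\int_0^{C_1}\psi(a_t[\pm1]u_{-\xi(\omega)}z)\,dt.$$
This shows that every limit of those empirical measures is at most $(2C_1/c)m_X$. Such a limit is an $a_t$-invariant probability measure, so it equals $m_X$ by ergodicity. ∎

## 5. Classification of causal measures

Call an ergodic causal measure *atomic* if, for some $k$, almost every $\theta_\omega$ is uniform on a $k$-point set $S(\omega)$.

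**Theorem 7.** *An ergodic causal measure $Q$ is either atomic or equal to $P\times m_X$.*

*Proof.* Since $g(\omega)$ is a bijection carrying $\theta_\omega$ to $\theta_{\sigma\omega}$, the function $\theta_\omega(\{z\})$ is invariant, and hence constant. If it is positive, $Q$ is atomic. Assume that it is zero.

Let $U=\{u_t\}$. States with a periodic $U$-orbit form a null set by Poincaré recurrence, because $F^n$ multiplies the period by $1/|\rho_n|$. By Dani's theorem [D], the ergodic $U$-invariant probability measures on $X$ are $m_X$ and the measures on periodic orbits. So it suffices to prove that $Q$ is $U$-invariant.

**Step 1: Bowen balls have exponentially small measure.**

Fix ε with $(6C+1)\varepsilon<c/2$, and a compact $K\subset X$ with $Q(z\notin K)<\varepsilon$. Draw $z,z'$ independently from $\theta_\omega$. They are almost surely distinct. Put
$$D_n=\log^+\big(1/d(z_n,z_n')\big),\qquad n\in\mathbb Z.$$
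Let $\mathcal E$ consist of the times at which $z_n\notin K$ and the times that are bad for the displacement from $z_n$ to $z_n'$. By (3), Lemma 4 applies for a suitable $R$. Define
$$\mathcal W_N(\omega,z)=\{z':D_n\ge R_1\text{ for }0\le n<N\}.$$

Let $A_N$ be the event that (1) fails on some interval $[-m,N)$ with $m\ge0$. Its probability is $O(e^{-\eta N})$. By Markov's inequality, Borel–Cantelli and the ergodic theorem, for $Q$-almost every $(\omega,z)$ and all large $N$ we have
$$\theta_\omega\{z':(\omega,z,z')\in A_N\}\le e^{-\eta N/2}$$
and
$$\sum_{-m\le n<N}\big(\kappa(\sigma^n\omega)+1_{\{z_n\notin K\}}\big)\le2\varepsilon(m+N)\quad\text{for all }m\ge0.$$

Take a typical $z'\in\mathcal W_N$ and run both states backwards. There is $m\ge0$ such that
$$D_n\ge R_1\ \text{ on }[-m,N),\qquad D_{-m}\le R_1+C+\varepsilon m.$$
Indeed, if $D_n<R_1$ for some $n<0$, let $-m$ be the time just after the last such $n$. Otherwise, Poincaré recurrence for the pair shows that $D_{-m}$ is bounded along a subsequence.

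If $A_N$ does not occur, (4) gives
$$c(m+N)\le\varepsilon m+6C\varepsilon(m+N)+O_\varepsilon(1),$$
which is false for large $N$. Therefore, almost surely,
$$\theta_\omega(\mathcal W_N(\omega,z))\le e^{-\eta N/2}\quad\text{for all large }N. \tag{6}$$

**Step 2: there are stable pairs.**

Let $r\le e^{-R_1}$ be small compared with the injectivity radius on $K$. We use Mañé's construction [M] of a partition $\mathcal P$ of $\Omega\times X$. One cell is $\{z\notin K\}$. Split $\{z\in K\}$ according to the first return time $k$. Then split the $k$th piece using a partition of $K$ into $O_r(e^{3Ck})$ sets of diameter at most $re^{-Ck}$. The return time is integrable by Kac's lemma, so $H(\mathcal P)<\infty$.

If $z\in K$, the states over ω that have the same $\mathcal P$-name as $z$ on $[0,N)$ lie in $\mathcal W_N(\omega,z)$. The chain rule, (6) and Fatou's lemma give
$$H\Big(\mathcal P\ \Big|\ \omega,\bigvee_{n\ge1}F^{-n}\mathcal P\Big)=\lim_N\frac1NH\Big(\bigvee_{0\le n<N}F^{-n}\mathcal P\ \Big|\ \omega\Big)>0.$$
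Now draw two points of law $Q$, independently given the σ-algebra conditioned on at the left. We obtain a new triple $(\omega,z,z')$ with three properties:

- Both $(\omega,z)$ and $(\omega,z')$ have law $Q$.
- Their $\mathcal P$-names agree at all times $n\ge1$.
- With positive probability, $z\ne z'$.

At the first visit $j\ge1$ to $K$, write $z_j'=hz_j$ with $d(h,1)\le re^{-Ck}$, where $k$ is the return time. The conjugates of $h$ along the run stay within $r$ of the identity up to the next visit. There the conjugate equals the new small displacement, by the choice of $r$. By induction, all forward conjugates of $h$ stay within $r$ of the identity.

Put $w_n=u_{-\xi_n}z_n$, so that $w_n=[1/\rho_n]w_0$, and define $w_n'$ in the same way. A matrix whose conjugates by $[b]$ stay bounded as $|b|\to\infty$ is lower triangular. Hence there are random $s$ and $t$, with $t=O(r)$, such that
$$w_n'=\exp(s\rho_ny^2)\,a_t\,w_n\qquad(n\ge0). \tag{7}$$

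Let $\mathcal T$ be the closed group of those $t$ for which $(\omega,w)\mapsto(\omega,a_tw)$ preserves $Q$. Both of our points equidistribute for $Q$, so (7) shows that $t\in\mathcal T$ almost surely.

If $\mathcal T=\mathbb R$, then $\theta_\omega$ is invariant under the dilations centred at $\xi(\omega)$. But $\theta_\omega$ depends only on the past, and ξ is non-atomic given the past. So $\theta_\omega$ is invariant under the dilations about two different points. The group they generate contains $U$, and we are done.

Otherwise $\mathcal T$ is discrete, and for small $r$ we get $t=0$. Then there is $M$ such that
$$p_0:=\Pr(1/M\le|s|\le M)>0.$$

**Step 3: leafwise measures.**

We use the standard leafwise measures of $Q$ along $U$; see [EiL, Theorem 6.3] and [L, §§3–4]. They are Radon measures $\mathcal L_p$ on $\mathbb R$, defined up to scalars and measurably for $p$ in a conull set, with $0\in\operatorname{supp}\mathcal L_p$. If $p$ and $u_tp$ both lie in that set, then $\mathcal L_p$ is proportional to the translate of $\mathcal L_{u_tp}$ by $t$. The measure $Q$ is $U$-invariant exactly when almost all $\mathcal L_p$ are Lebesgue.

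By uniqueness of leafwise measures,
$$\mathcal L_{F^np}\propto[1/\rho_n]_*\mathcal L_p. \tag{8}$$
Also, $\mathcal L_{(\omega,z)}$ is determined by $\theta_\omega$ and $z$, so it does not depend on the future input. We normalize $\mathcal L_p$ by the integral of a fixed nonnegative function in $C_c(\mathbb R)$ that is positive at 0.

Let Σ be the set of $p$ for which $\mathcal L_p$ is proportional to a nontrivial translate of itself. This set is invariant.

Suppose $Q(\Sigma)=1$. The translations preserving $\mathcal L_p$ up to a scalar form a nontrivial closed group, which $F^n$ rescales by $1/\rho_n$. By recurrence, this group is $\mathbb R$. Thus $\mathcal L_p\propto e^{b(p)t}dt$ with $b(F^np)=\rho_nb(p)$, and recurrence gives $b=0$. So $Q$ is $U$-invariant.

It remains to rule out $Q(\Sigma)=0$.

**Step 4: the drift.**

Suppose $Q(\Sigma)=0$. Put
$$\tau_n(\omega)=\min\{k\ge n:|\rho_k|\le\rho_n^2\}.$$
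By Lemma 2(b) and the cocycle identity, $\tau_n=O(n)$, $|\rho_{\tau_n}|\asymp\rho_n^2$, and $n\mapsto\tau_n(\omega)$ has uniformly bounded multiplicity. Consequently every measurable set $\mathcal K$ satisfies
$$\sum_{n\le N}Q\{p:F^{\tau_n}p\notin\mathcal K\}=O\big(N\,Q(\mathcal K^c)\big).$$
By Lusin's theorem, choose a compact $\mathcal K$ inside the conull set of Step 3, disjoint from Σ, on which $\mathcal L$ is continuous. Take its measure so close to 1 that $Q\{F^{\tau_n}p\notin\mathcal K\}<p_0/8$ for infinitely many $n$.

For such an $n$, take the triple from Step 2. Form $\tilde\omega$ by keeping the coordinates of ω before time $n$ and resampling the rest from $P(\cdot\mid\mathcal F_n)$. By causality, $(\tilde\omega,z)$ and $(\tilde\omega,z')$ each have law $Q$. The difference
$$\Delta=\xi_n(\tilde\omega)-\xi_n(\omega)$$
has a law that does not depend on $n$ and has no atom at 0. Choose $\Delta_0>0$ with $\Pr(|\Delta|<\Delta_0)<p_0/4$.

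Write $\tau=\tau_n(\omega)$ and $\tilde\tau=\tau_n(\tilde\omega)$. With positive probability we have $1/M\le|s|\le M$ and $|\Delta|\ge\Delta_0$, and the four points
$$q=F^\tau(\omega,z),\quad q'=F^\tau(\omega,z'),\quad p=F^{\tilde\tau}(\tilde\omega,z),\quad p'=F^{\tilde\tau}(\tilde\omega,z')$$
all lie in $\mathcal K$. Choose one typical outcome of this kind for each such $n$.

By (7), the displacement at time $n$ is $s\rho_n(y-\xi_n(\omega))^2$. Put $b=\rho_n/\rho_{\tilde\tau}(\tilde\omega)$. Transporting along $\tilde\omega$, the displacement from $p$ to $p'$ is
$$s\rho_nb\,\Big(\Delta+\frac{y-\xi_{\tilde\tau}(\tilde\omega)}b\Big)^2.$$
Here $|\rho_nb|\asymp1$ and $|b|\to\infty$. Along a subsequence, this displacement converges to a nonzero constant $t$. The same computation with $\Delta=0$ shows that the displacement from $q$ to $q'$ tends to zero.

After passing to a further subsequence, we have in $\mathcal K$
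$$p\to p_\infty,\qquad p'\to u_tp_\infty,\qquad q,q'\to q_\infty.$$
Since ω and $\tilde\omega$ have the same past, (8) gives
$$\mathcal L_p\propto[b']_*\mathcal L_q,\qquad \mathcal L_{p'}\propto[b']_*\mathcal L_{q'},$$
with the same factor $b'=\rho_\tau(\omega)/\rho_{\tilde\tau}(\tilde\omega)$ in both, and $|b'|\asymp1$. Continuity on $\mathcal K$ yields $\mathcal L_{p_\infty}\propto\mathcal L_{u_tp_\infty}$. Hence $p_\infty\in\Sigma$, a contradiction. ∎

## 6. Atomic measures and the proof of Theorem B

For an atomic measure with fibres $S(\omega)$, write $S_n=S(\sigma^n\omega)$. This set is $\mathcal F_n$-measurable, and $S_{n+1}=g_nS_n$.

**Proposition 8.** *Given $S$ and $\varepsilon'>0$, there is $r>0$ with the following property. Let $(Y_n)_{n\ge0}$ be adapted to an admissible filtration, with $d(Y_{n+1},g_nY_n)=O(e^{-3\chi n})$. Almost surely, one of the following holds:*

(i) *$d(Y_n,S_n)\le e^{-\chi n}$ for all large $n$;*

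(ii) *the set $\{n:d(Y_n,S_n)<r\}$ has upper density at most $\varepsilon'$.*

*Proof.* Choose ε with $8C\varepsilon<\chi/2$ and $6C\varepsilon/c\le\varepsilon'$. Choose a compact $K$ and $r_0>0$ such that, with probability greater than $1-\varepsilon$, the set $S$ lies in $K$ and is $r_0$-separated.

Let $\mathcal E$ consist of the times at which this fails for $S_n$, together with the times that are bad for the displacement from the nearest point of $S_n$ to $Y_n$. Its upper density is at most $3\varepsilon$. Put
$$D_n=\min\big\{\log^+(1/d(Y_n,S_n)),\ 2\chi n\big\}.$$
For large $n$ we have $|D_{n+1}-D_n|\le C$.

Take $R$ large in terms of $K$, $r_0$ and $L$. Suppose $n\notin\mathcal E$ is large and $R\le D_n<2\chi n$. During the next $L$ steps the nearest point of $S_n$ remains nearest, and the accumulated error is smaller than $d(Y_n,S_n)$. So (3) gives $D_{n+L}\le D_n-cL$.

If (i) fails, there are arbitrarily large $m$ with $D_m\le\chi m$. If there were a first $N>m$ with $D_N=2\chi N$, then (4) would give
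$$2\chi N\le\chi m+8C\varepsilon N+O_\varepsilon(1),$$
which is impossible for large $m$. So (4) applies on $[m,N)$ for all $N$. This gives (ii) with $r=e^{-R_1}$. ∎

**Corollary 9.** *There are at most countably many atomic ergodic causal measures.*

*Proof.* Let $Q\ne Q'$ be two of them, with fibres $S$ and $S'$. The graph of $S$ is $Q'$-null. Otherwise ergodicity would give $Q'\ll Q$, and so $Q'=Q$.

Apply Proposition 8 to $S$, with $\varepsilon'=1/2$ and $Y_n=z_n$ under $Q'$. Recurrence excludes (i). By (ii) and the ergodic theorem, the Hausdorff distance between $S$ and $S'$ is at least $r$ with probability at least $1/2$, and $r$ does not depend on $S'$.

Thus these random finite sets form a discrete subset of the space of random compact sets, with the topology of convergence in probability. That space is separable and metrizable, so the subset is countable. ∎

**Proof of Theorem B.** By Lemma 2(c), Proposition 8 applies to $Y_n=Z_n$. By Corollary 9, its conclusion holds almost surely for all $S$ and all rational $\varepsilon'>0$ at once.

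*Case 1: (i) fails for every $S$.* Fix $S$ and $\varepsilon'$. Choose a compact $\Omega_0$ of measure greater than $1-\varepsilon'$ on which $S$ is continuous. The set
$$\{(\omega,z):\omega\notin\Omega_0\ \text{ or }\ d(z,S(\omega))<r\}$$
is open, contains the graph of $S$, and is visited with upper density at most $2\varepsilon'$. Hence every limit in Proposition 5 gives zero mass to every such graph. By Theorem 7, every limit is $P\times m_X$. By Lemma 6, $f(x_0)$ is generic.

*Case 2: (i) holds for some $S$.* Let $\iota(\omega)>0$ be the minimum of the injectivity radii at the points of $S(\omega)$ and the distances between those points. The function $\log\iota\circ\sigma-\log\iota$ is bounded. The ergodic theorem and recurrence give $\log\iota(\sigma^n\omega)=o(n)$.

For large $n$, write $Z_n=h_n\zeta_n$ with $\zeta_n\in S_n$ and $d(h_n,1)\le e^{-\chi n}$. By the estimate on ι, a representation with exponentially small $h_n$ is unique. Comparing consecutive times gives
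$$\zeta_{n+1}=g_n\zeta_n,\qquad h_{n+1}=e_ng_nh_ng_n^{-1}.$$
It follows that $h_n^{-1}B_n=g^{(n)}M$ for a fixed $M\in G$ with $M\Gamma\in S(\omega)$. By Lemma 2(c),
$$g^{(n)}Mf(x_0)=\xi_n+o(1)=g^{(n)}\xi_0+o(1).$$
Since $g^{(n)}$ expands, $Mf(x_0)=\xi_0$. So $(\omega,M\Gamma)$ belongs to
$$\Xi=\{(\omega,h\Gamma):\xi(\omega)\in h\Gamma f(x(\omega))\}.$$

The fibres $S(\omega)$ are finite. So, by the ergodic theorem, for almost every ω each point of $\{\omega\}\times S(\omega)$ that lies in Ξ returns to Ξ with positive frequency. At a return time $n$ we have $\xi_n\in g^{(n)}M\Gamma f(x_n)$, which says that $f(x_0)\in\Gamma f(x_n)$. ∎

## 7. Proof of Theorem A

By Proposition 5, Lemma 6 and Theorem 7, it suffices to prove the following.

**Proposition 10.** *If the $\varphi_i$ are affine, there is no atomic ergodic causal measure.*

*Proof.* Suppose $Q$ is one, with $k$-point fibres $S$. Let $\bar\theta=\int\theta_\omega\,dP$. We show that $\bar\theta$ is concentrated on very few small balls. We then reach a contradiction by recovering the input from the two end states of a run.

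**Step 1: two pasts with a common continuation.**

Let Π be the law of ω together with an independent past $\omega'=(\omega_j')_{j<0}$, both distributed according to $P$. Put $W=\omega_0\dots\omega_{N-1}$ and define
$$d\Pi_N=\frac{P(W\mid\omega')}{P(W)}\,d\Pi.$$
Under $\Pi_N$, both ω and the concatenation $\omega'W$ are distributed according to $P$. By the Shannon–McMillan and ergodic theorems, the logarithm of the density is $o(N)$ in $\Pi_N$-probability. Therefore:

(∗) Events of exponentially small Π-probability have $\Pi_N$-probability tending to zero.

Select measurably a point $Y_0\in S(\omega')$, and put $Y_n=g^{(n)}Y_0$. Under Π, this sequence is adapted to the admissible filtration generated by $\mathcal F_n$ and $\omega'$.

Under $\Pi_N$, Lemma 2(d) shows that for $n\le N$ the point $Y_n$ lies in the fibre over the past $\omega'\omega_0\dots\omega_{n-1}$. This past shares its last $n$ symbols with the past of $\sigma^n\omega$. Approximating $S$ in probability by functions of finitely many coordinates, we find that
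$$d(Y_n,S_n)\to0\quad\text{in $\Pi_N$-probability as $n\to\infty$, uniformly in }N\ge n. \tag{9}$$

Take $\mathcal E$ and $R$ as in the proof of Proposition 8, with $6C\varepsilon<c/8$. If $Y_0\notin S_0$, then Lemma 4 applies to $D_n=\log^+(1/d(Y_n,S_n))$. No truncation is needed, since the run is exact.

By Lemma 3, (∗) and the ergodic theorem, $\#(\mathcal E\cap[0,N))\le3\varepsilon N$ with $\Pi_N$-probability tending to 1. By (9), with probability tending to 1 we also have $D_n\ge R_1$ for at least half of the $n<N$. Then (4) gives $D_0\ge cN/4$. With $a=c/4$, we conclude that
$$\Pi_N\big(d(Y_0,S_0)\le e^{-aN}\big)\to1. \tag{10}$$

**Step 2: few balls carry the state.**

Fix an arbitrarily small $\varepsilon_1>0$. Call $z$ *heavy* if the closed ball of radius $e^{-aN}$ about $z$ has $\bar\theta$-measure at least $e^{-\varepsilon_1N}$. By independence,
$$\Pi\big(Y_0\text{ is not heavy and }d(Y_0,S_0)\le e^{-aN}\big)\le ke^{-\varepsilon_1N}.$$
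By (∗) and (10), $Y_0$ is heavy with probability tending to 1. Apply this to $k$ selections that enumerate $S(\omega')$. It follows that the heavy points have $\bar\theta$-measure tending to 1.

By taking a maximal disjoint family of balls, we cover the heavy points by at most $e^{\varepsilon_1N}$ balls of radius $2e^{-aN}$.

**Step 3: the end states determine the input.**

Put $n=\lfloor aN/(2C)\rfloor$, and choose a compact $K$ with $\bar\theta(K)>3/4$. For large $N$, with $Q$-probability at least $1/2$, we have $z_0\in K$ and both $z_0$ and $z_n$ are heavy. Divide this event into classes according to:

- the covering balls that contain $z_0$ and $z_n$;
- the sign of $\rho_n$;
- the values of $\log|\rho_n|$ and $\xi_0$, to within a small constant $r$.

There are $O_r(Ne^{2\varepsilon_1N})$ classes.

For $(\omega,z)$ and $(\tilde\omega,\tilde z)$ in one class, put $h=g^{(n)}(\omega)^{-1}g^{(n)}(\tilde\omega)$. This affine map has slope $1+O(r)$, and
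$$h\,\xi(\tilde\omega)=\xi(\omega)+O(\lambda^n). \tag{11}$$
Thus $d(h,1)=O(r)$.

Since $g^{(n)}(\omega)^{-1}$ is $e^{aN/2}$-Lipschitz, we also have $d(h\tilde z,\tilde z)\le8e^{-aN/2}$. If $r$ is small compared with the injectivity radius on $K$, this forces $d(h,1)\le8e^{-aN/2}$. By (11), $|\xi(\omega)-\xi(\tilde\omega)|\le e^{-a'N}$ for large $N$, where $a'>0$ does not depend on $\varepsilon_1$.

So, with probability at least $1/2$, ξ lies within $e^{-a'N}$ of a deterministic set of at most $e^{3\varepsilon_1N}$ points.

Let $y_*$ be one of these points, and put $J=[0,a'N/(2C))\cap\mathbb Z$. If $|\xi-y_*|\le e^{-a'N}$, then
$$|\xi_j-g^{(j)}y_*|\le e^{-a'N/2}\qquad(j\in J).$$
Use Lemma 3 with $\varepsilon=1/4$. For large $N$, every $j\in J$ is then bad for the adapted polynomial $V_j(y)=y-g^{(j)}y_*$.

The event $\sum_{j\in J}\kappa(\sigma^j\omega)>|J|/4$ has probability $o(1)$ and does not depend on $y_*$. A union bound over $y_*$ therefore gives
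$$\tfrac12\le o(1)+O\big(e^{3\varepsilon_1N-\eta a'N/(2C)}\big).$$
This is false when $\varepsilon_1$ is small. ∎

## 8. Analytic systems

**Lemma 11.** *In Theorem B, suppose that $f$ and the $\varphi_i$ are real-analytic. For almost every ω such that $f(x_0)$ is not generic, there are infinitely many $n$ with $f\Phi_n=\gamma_nf$ identically on $I$ for some $\gamma_n\in\Gamma$. Two of these $\Phi_n$ do not commute.*

*Proof.* For each composition φ of the $\varphi_i$ and each $\gamma\in\Gamma$, the equation $f\varphi=\gamma f$ holds either identically or on a countable set. The measure μ is non-atomic, so almost surely no $x_n$ lies in any of these countable sets. Theorem B gives the first assertion.

Commuting contractions have the same fixed point. If all these $\Phi_n$ commuted, that point would be $x_0$. There are only countably many fixed points of compositions, so this has probability zero. ∎

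**Proof of Theorem C.** Lemma 11 with $f=\mathrm{id}$ shows that (2) implies (1).

Conversely, let $v,w$ be words whose compositions $\varphi_v,\varphi_w$ lie in Γ and do not commute. Their attracting fixed points are quadratic irrationals. These points are distinct, since otherwise the two maps would also share the conjugate fixed point and would commute. After passing to powers, we may assume that $|v|=|w|=k$ and $\varphi_v(I)\cap\varphi_w(I)=\emptyset$.

Let $P$ be the average of the $k$ shifts of the law of a fair independent concatenation of $v$ and $w$. It is ergodic. The measure μ dominates $1/k$ times the natural measure on the attractor of $\{\varphi_v,\varphi_w\}$, which has positive dimension. So $P$ is non-degenerate.

For a point of this attractor and $k\mid n$, we have $\Phi_n\in\Gamma$ and hence $Z_n=\widehat{\Phi_n}\Gamma$. By bounded distortion, the Möbius maps $\widehat{\Phi_n}$ stay in a compact subset of $G$. As in Lemma 6, the orbit $(a_tu_{-x}\Gamma)_{t\geq0}$ is then bounded. By Dani's correspondence $x$ is badly approximable, so it is not CF-normal. ∎

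**Proof of Corollary D.** Elements of $\mathrm{PGL}_2(\mathbb Q)$ preserve CF-normality by [V]. Conversely, let ψ be a nonconstant analytic function that preserves it.

Choose a local inverse of ψ, and a nonconstant rational affine map $q$ that sends $I=[0,1]$ into the domain of this inverse. Put $f=\psi^{-1}q$. Use the maps $1/(2+y)$ and $1/(3+y)$ with fair independent digits. Then $\psi(f(x_0))=q(x_0)$ is badly approximable, so $f(x_0)$ is never CF-normal.

Lemma 11 gives $f\Phi_n=\gamma_nf$ for infinitely many $n$. Taking Schwarzian derivatives,
$$(\mathcal Sf\circ\Phi_n)\,(\Phi_n')^2=\mathcal Sf.$$
Letting $n\to\infty$ gives $\mathcal Sf=0$, so $f$ is a Möbius map.

By Lemma 11, its matrix $Y$ satisfies $YM_j=M_j'Y$ for $j=1,2$, where $M_j,M_j'\in\mathrm{GL}_2(\mathbb Z)$ and $M_1,M_2$ do not commute. Only scalars commute with two non-commuting $2\times2$ matrices. So this rational linear system in $Y$ has a one-dimensional solution space, and $Y$ is proportional to a rational matrix. Thus $f$, and hence ψ, belongs to $\mathrm{PGL}_2(\mathbb Q)$. ∎

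## References

- [AG] M. Aka, S. Gonen Cohen, *Equidistribution of Hecke neighbours and continued fraction patterns*, arXiv:2611.15558.
- [BHZ] T. Bénard, W. He, H. Zhang, *Khintchine dichotomy for self-similar measures*, arXiv:2409.08061.
- [BQ] Y. Benoist, J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011).
- [CV] O. Carton, J. Vandehey, *Preservation of normality by non-oblivious group selection*, arXiv, May 2019.
- [D] S. G. Dani, *Invariant measures of horospherical flows on noncompact homogeneous spaces*, Invent. Math. 47 (1978).
- [EFS] M. Einsiedler, L. Fishman, U. Shapira, *Diophantine approximations on fractals*, Geom. Funct. Anal. 21 (2011).
- [EiL] M. Einsiedler, E. Lindenstrauss, *Diagonal actions on locally homogeneous spaces*, Clay Math. Proc. 10 (2010).
- [EsL] A. Eskin, E. Lindenstrauss, *Random walks on locally homogeneous spaces*, preprint.
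- [EM] A. Eskin, M. Mirzakhani, *Invariant and stationary measures for the SL(2,ℝ) action on moduli space*, Publ. Math. IHÉS 127 (2018).
- [EMM] A. Eskin, M. Mirzakhani, A. Mohammadi, *Isolation, equidistribution, and orbit closures for the SL(2,ℝ) action on moduli space*, Ann. of Math. 182 (2015).
- [H] B. Host, *Nombres normaux, entropie, translations*, Israel J. Math. 91 (1995).
- [HS] M. Hochman, P. Shmerkin, *Equidistribution from fractal measures*, Invent. Math. 202 (2015).
- [Im] *Khintchine dichotomy for images of self-similar measures and almost random walks*, arXiv:2610.13099.
- [L] E. Lindenstrauss, *Invariant measures and arithmetic quantum unique ergodicity*, Ann. of Math. 163 (2006).
- [Ma] C. Manai, *On normality preserving operations*, arXiv:2609.24665.
- [M] R. Mañé, *A proof of Pesin's formula*, Ergodic Theory Dynam. Systems 1 (1981).
- [PS] R. Prohaska, C. Sert, *Markov random walks on homogeneous spaces and Diophantine approximation on fractals*, Trans. Amer. Math. Soc. 373 (2020).
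- [Sh] R. Shi, *Convergence of measures under diagonal actions on homogeneous spaces*, Adv. Math. 229 (2012).
- [SW] D. Simmons, B. Weiss, *Random walks on homogeneous spaces and Diophantine approximation on fractals*, Invent. Math. 216 (2019).
- [V] J. Vandehey, *Non-trivial matrix actions preserve normality for continued fractions*, Compos. Math. 153 (2017).
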